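\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\step}[1]{\medskip\noindent\emph{Step #1.}}
\newcommand{\Pa}{\mathcal P}
\newcommand{\hd}{\hat d}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{\bf Quasi-isometric Embeddings of the Graph of Pants Decompositions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Many graphs built from a surface have no symmetries except those of the surface. Ivanov proved this for the curve complex \cite{Iv}, and Margalit proved it for the pants graph \cite{Ma}. In this paper we show that a map between pants graphs comes coarsely from a homeomorphism even when it is assumed to be neither simplicial nor surjective.

We write $S=S_{g,p}$ for the connected orientable surface of genus $g$ with $p$ punctures, $\xi(S)=3g-3+p$ for its complexity, and $\Pa(S)$ for its pants graph.

Margalit's theorem has been extended in two directions. Aramayona dropped surjectivity: if $\xi(S)\ge2$, every injective simplicial map $\Pa(S)\to\Pa(S')$ is obtained by embedding $S$ in $S'$ and adding a fixed multicurve \cite{Ar}. A finite version is in \cite{HLM}. Bowditch dropped simpliciality: for all but finitely many $S$, including those with $g+p\ge7$, every quasi-isometry of $\Pa(S)$ is close to a mapping class \cite{Bo1,Bo3}. Mangioni--Sisto gave another proof for spheres \cite{MS}. We drop both assumptions.

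\bigskip\noindent{\bf Main Theorem.} {\em Let $S=S_{g,p}$ with $g\ge3$ or $g+p\ge7$, and let $S'$ be a connected orientable surface with $1\le\xi(S')\le\xi(S)$. If $f:\Pa(S)\to\Pa(S')$ is a $(K,K)$-quasi-isometric embedding, then there is a homeomorphism $h:S\to S'$ such that
\[ d(f(x),h(x))\le C\qquad\text{for all }x\in\Pa(S), \]
where $C$ depends only on $K$ and $S$.}

\bigskip
In particular, every quasi-isometric embedding of $\Pa(S)$ in itself is coarsely surjective. By Brock's equivariant quasi-isometry \cite{Br}, the same statements hold for Teichm\"uller space with the Weil--Petersson metric.

The hypothesis on $S'$ is optimal. In Section 6 we show that when $\xi(S')=\xi(S)+1$, a quasi-isometric embedding need not be close to any simplicial embedding. The hypothesis on $S$ holds for all closed surfaces of genus at least $3$ and whenever $\xi(S)\ge8$. One would like to assume only $\xi(S)\ge4$, as in Bowditch's theorem on embeddings of mapping class groups \cite{Bo2}. We fall short of this by six surfaces: $S_{1,4}$, $S_{1,5}$, and $S_{2,p}$ with $1\le p\le4$. For these we prove only the results of Section 4.

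The proof has two parts. In Section 4 we show that $\xi(S')=\xi(S)$, and that $f$ induces a map $\phi$, preserving disjointness, on the set of one-holed tori and thrice-punctured disks. This follows Bowditch's strategy and rests on his theorem about products of trees. Related uses of branching appear in \cite{BBP,FS,HS}. In Section 5 we show by induction that $\phi$ comes from a homeomorphism. The two smallest cases are combinatorial, and we treat them first, in Section 3.

The difficulty is that $\phi$ is not known to be injective, let alone bijective. A Farey graph contains many quasi-isometric copies of itself, so different subsurfaces might have the same image. We rule out such collapsing by counting punctures in genus zero. In genus at least three we use a functional equation, which forces homology classes to vary affinely under Dehn twists.

\section{The Graphs}

\paragraph{Domains and Regions.} A {\em domain} is an isotopy class of connected essential subsurfaces with $\xi\ge1$. When a domain is viewed as a surface in its own right, its boundary curves count as punctures. A {\em region} is a possibly empty union of disjoint domains. Total complexity increases along proper inclusions of regions. We write $V^\perp$ for the region formed by those complementary components of $V$ that are domains.

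The {\em span} of a set of domains is the smallest region containing them. A domain disjoint from each of them is disjoint from the span. We write $V\wedge V'$ for the span of the domains contained in both $V$ and $V'$, and $N(\cdot)$ for a regular neighborhood.

A {\em handle} is an unpunctured torus with one boundary curve. A {\em triple} is a disk with three punctures. These are the {\em terminal} domains. If $\xi(S)\ge3$, then $S$ contains two disjoint terminal domains.

\paragraph{Weights.} The {\em weight} of a connected surface is $w=\xi+1$, and weights add over components. Cutting along a separating curve preserves weight, and cutting along a nonseparating curve lowers it by one. Hence
\begin{equation}\label{wt}
w(V)+w(V^\perp)\le w(S),
\end{equation}
and the inequality is strict if $V$ has a nonseparating boundary curve or a complementary pair of pants.

Let $\nu=\lfloor w(S)/2\rfloor$. A {\em full family} is a set of $\nu$ disjoint domains of complexity one. By repeatedly cutting off terminal domains, we can extend any set of disjoint terminal domains to a full family.

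\paragraph{Pants Graphs.} The vertices of $\Pa(S)$ are pants decompositions, and its edges are elementary moves. In complexity one it is the Farey graph, which is quasi-isometric to a tree of infinite valence. The pants graph of a disconnected surface is the product over its components. For a region $V$, the decompositions containing $\partial V$ form a subgraph $Q(V)=\Pa(V)\times\Pa(V^\perp)$. A {\em slice} of $V$ is a subgraph $\Pa(V)\times\{z\}$.

Write $d_U$ for distance after projection to the curve graph of $U$. Let $[t]=t$ if $t$ exceeds a large threshold, and $[t]=0$ otherwise. The symbol $\asymp$ allows uniform additive and multiplicative errors. We use the following standard facts \cite{MM,BKMM,BHS2}. Sums run over domains, so annuli are omitted.

\begin{itemize}
\item[(G1)] There is a projection $\pi_V:\Pa(S)\to\Pa(V)$ with $d(\pi_Vx,\pi_Vy)\asymp\sum_{U\subset V}[d_U(x,y)]$. Coning off the slices of the subdomains of $V$ gives a metric $\hd_V$ with $\hd_V(x,y)\asymp\sum_{U\not\subset V}[d_U(x,y)]$ \cite[\S2]{BHS1}. Both formulas hold for all large thresholds. Thus
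\[ d(x,y)\asymp \hd_V(x,y)+d(\pi_Vx,\pi_Vy),\qquad \hd_{V\wedge V'}\asymp\hd_V+\hd_{V'}. \]
\item[(G2)] We have $d(x,Q(V))\asymp\sum[d_U(x,\partial V)]$, summed over the domains $U$ cut by $\partial V$. If $d_U(x,y)$ is large, then $d(x,Q(U))$ is bounded in terms of $d(x,y)$.
\item[(G3)] If $V$ is a domain with $\xi(V)\le2$, then $\Pa(V)$ is hyperbolic \cite{BF}.
\item[(G4)] There is a coarse median on $\Pa(S)$ which projects to the center of a triangle in each curve graph. Each asymptotic cone, with the induced median, is bi-Lipschitz to a complete median metric space of rank at most $\nu$ \cite{Bo3}.
\end{itemize}

We also use \cite[Proposition 4.8]{Bo2}. Let $T$ be a product of $\nu$ real trees, each of whose points has valence at least three. Then a continuous injection with closed image from $T$ to a complete median metric space of rank at most $\nu$ preserves medians.

\paragraph{Curve Graphs.} A map of graphs is {\em edge-preserving} if it takes adjacent vertices to distinct adjacent vertices. Irmak proved that every edge-preserving self-map is induced by a homeomorphism for the curve graph of $S_{0,n}$, $n\ge5$ \cite{Ir1}, and for the graph of nonseparating curves of $S_{g,p}$, $g\ge2$ \cite{Ir2}.

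\paragraph{Connectivity.} We prove connectivity by Putman's method \cite{Pu}. Suppose that a group acts transitively on the vertices of a graph, and that each generator takes a base vertex to itself or to a neighbor. Then the graph is connected.

For braid groups we use the standard half twists. In genus at least two we use the standard generators \cite[\S4.4]{FM} in the following form. Given a nonseparating arc with endpoints on the boundary, the pure mapping class group is generated by twists about nonseparating curves that meet the arc at most once.

\section{Spheres With Seven and Eight Punctures}

In this section $S=S_{0,n}$. Two triples are {\em close} if their boundaries cross twice and they have two punctures in common. Their intersection is a twice-punctured disk, and they {\em share} its boundary. Close pairs and the cycles below come from Bowditch's study of automorphisms \cite{Bo1}, which also classifies the heptagons. We give direct arguments that assume no injectivity.

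\paragraph{3.1. Close Pairs.} {\em Let $n\in\{7,8\}$ and $\xi(S')=n-3$. Let $\phi$ take triples of $S$ to terminal domains of $S'$, preserving disjointness. Then $S'\cong S$, and $\phi$ takes close pairs to close pairs.}

Draw a simple closed polygon through the punctures, and number them modulo $n$. Let $D_i$ be a neighborhood of the subarc through $i-1,i,i+1$. Any close pair arises as $D_0,D_1$. The domains $E_i=\phi(D_i)$ and $E_j$ are disjoint when $i$ and $j$ have cyclic distance at least three. We put all curves and arcs in minimal position.

\step1 The disjointness graph of the $D_i$ has an odd cycle. If $S'$ has genus one, its graph of terminal domains is bipartite, since there are no two disjoint handles and no two disjoint triples. In genus two there are no triples, and disjoint handles have complementary homology, so the graph is again bipartite. Hence $S'$ is a sphere.

A puncture of $S'$ lies in at most three of the $E_i$, and in three only if they are consecutive. There are $3n$ incidences, so equality holds for each puncture. (This is Katona's cycle count.) If $m_i$ punctures lie in $E_{i-1},E_i,E_{i+1}$, then $m_{i-1}+m_i+m_{i+1}=3$. As $3\nmid n$, every $m_i$ equals $1$. So we may number the punctures of $S'$ so that $E_i$ contains $i-1,i,i+1$.

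A triple in a four-punctured disk is the complement of a {\em tether}, an arc from the boundary to the omitted puncture. If two tethers to different punctures cross $m$ times, then the boundaries of the triples cross $4m+2$ times.

\step2 Let $n=8$. The connected sets $E_0\cup E_1$ and $E_4\cup E_5$ are disjoint, so $E_0$ and $E_1$ lie in a disk with punctures $7,0,1,2$. The triple $E_3$ misses $E_0$ and joins the puncture $2$ to the outside of this disk. So it contains the tether of $E_0$. Likewise $E_6$ contains the tether of $E_1$. Since $E_3$ and $E_6$ are disjoint, $E_0$ and $E_1$ are close.

\step3 Let $n=7$, and define odd numbers $a_i$ by $2a_i=i(\partial E_i,\partial E_{i+1})$. The curves $\partial E_3$ and $\partial E_5$ can meet only in the pair of pants outside $E_2\cup E_6$. There the first has $a_2$ arcs based on $\partial E_2$, and the second has $a_5$ arcs based on $\partial E_6$. Thus
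\[ i(\partial E_3,\partial E_5)=2a_2a_5. \]
In the complement of $E_4$, let $x$ and $y$ be the tethers of $E_0$ and $E_1$. They cross $(a_0-1)/2$ times. In this disk $\partial E_3$ has $a_3$ arcs surrounding $x$, and $\partial E_5$ has $a_4$ arcs surrounding $y$. Each pair of these arcs crosses at least $2(a_0-1)$ times. So $a_2a_5\ge a_3a_4(a_0-1)$. Setting $b_j=a_{2j}$ and rotating indices, we get
\begin{equation}\label{hept}
b_{j-1}b_{j+1}\ge b_{j-2}b_{j+2}(b_j-1).
\end{equation}

In particular, $b_{j-1}=b_{j+1}=1$ forces $b_j=1$. So if some term exceeds $1$, then $b_j,b_{j+1}\ge3$ for some $j$. Multiplying (\ref{hept}) for $j$ and $j+1$ gives $b_{j-2}b_{j+3}\le9/4$. Hence $b_{j+3}=b_{j+5}=1$, and then $b_{j+4}=1$. In all cases three consecutive terms equal $1$. It remains to see that this propagates, that is, that $a_5=a_0=a_2=1$ implies $a_3=a_4=1$.

Here $x$ and $y$ are disjoint. The disk $Z=N(E_4\cup x\cup y)$ has five punctures and contains $E_3$ and $E_5$. We recover $E_4$ by cutting $Z$ along disjoint arcs $x',y'$ from $\partial Z$ to the punctures $2,6$. The arc $x'$ misses $E_5$, and $y'$ misses $E_3$.

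Since $\partial E_3$ and $\partial E_5$ cross twice, $Z-(E_3\cup E_5)$ is an unpunctured annulus. Its inner boundary consists of one arc of each curve. The arc $x'$ begins by crossing this annulus to $\partial E_3$. A second passage of $y'$ through the annulus would avoid that segment, and so would form a bigon with $\partial E_5$. Thus $y'$ crosses $\partial E_5$ once, and $a_4=1$. By symmetry $a_3=1$.

\paragraph{3.2. The Homeomorphism.} {\em Let $n\ge7$. A self-map $\phi$ of the set of triples of $S_{0,n}$ which preserves disjointness and closeness is induced by a homeomorphism.}

We build an edge-preserving map $\psi$ of the curve graph, using the following observation. Given an embedded path through five punctures, the triples around its first three and last three punctures are close to a common triple. So their images have a puncture in common.

Let $\alpha$ surround two punctures. A triple containing $\alpha$ is given by an arc from $\alpha$ to a third puncture. Let $D,D',D''$ be given by disjoint arcs to different punctures. Choose a triple $D^*$, disjoint from $D\cup D'$, such that the observation applies to $D''$ and $D^*$. It shows that $\phi D''$ contains a puncture $q$ outside the disk $\phi D\cup\phi D'$. The curves that $\phi D''$ shares with $\phi D$ and with $\phi D'$ lie in this disk. Both become isotopic to $\partial\phi D''$ when $q$ is filled in, so they are equal. By symmetry all three images share one curve.

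By Putman's method, the triples containing $\alpha$ are connected through close pairs. The same method, applied to the braid group outside $D$, connects the pairs $(D,D')$ sharing $\alpha$ through configurations $D,D',D''$ as above. So the curve shared by $\phi D$ and $\phi D'$ depends only on $\alpha$. Call it $\psi(\alpha)$. It lies in $\phi D$ whenever $\alpha\subset D$.

Next let $X$ be a disk with $k$ punctures, where $3\le k\le n-3$. Its triples are connected through close pairs, so their images have connected span. This span contains at least $k$ punctures, by induction on $k$. Indeed, when a puncture is added to $X$, choose $D^*$ containing that puncture and disjoint from the old disk. The observation then supplies a new puncture in the span.

Applying this to both sides of $\partial X$, we find that the two spans are complementary disks with $k$ and $n-k$ punctures. Let $\psi(\partial X)$ be their common boundary.

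Distinct disjoint curves bound disjoint disks which together omit a puncture. A twice-punctured disk among these can be enlarged to a triple, keeping the disks disjoint. It follows that the image curves bound disjoint disks with the same numbers of punctures. So $\psi$ is edge-preserving, and \cite{Ir1} applies.

\section{Proof of $\xi(S')=\xi(S)$}

In this section $S$ is connected, but $S'$ may be disconnected, with all components of positive complexity. We assume that $w(S')\le w(S)$ and that $f:\Pa(S)\to\Pa(S')$ is a $(K,K)$-quasi-isometric embedding. {\em Uniform} constants depend only on $K$ and $S$.

\paragraph{4.1. Products.} {\em Suppose $\xi(S)\ge3$. For each terminal domain $Y$, with complement $W$, there is a domain $\phi(Y)\subset S'$ such that $f|_{Q(Y)}$ is uniformly close to a product of uniform quasi-isometric embeddings
\[ f_Y\times f_W:\Pa(Y)\times\Pa(W)\to\Pa(\phi Y)\times\Pa((\phi Y)^\perp). \]
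Disjoint terminal domains have disjoint images.}

Let $Y_1,\dots,Y_\nu$ be a full family, and let $Q=\prod\Pa(Y_i)\subset\Pa(S)$. An {\em $i$-fiber} is a copy of the $i$th factor. For $x\in Q$, let $B_i(x,R)$ be the $R$-ball about $x$ in its $i$-fiber. For a region $V\subset S'$, put
\[ e_i(V,x,R)=R^{-1}\diam_{\hd_V}f(B_i(x,R)). \]

\step1 {\em For each $\epsilon>0$ and each uniformly large $R$, every $x$ admits disjoint domains $V_1,\dots,V_\nu$ with $e_i(V_i,x,R)\le\epsilon$.}

Take a sequence of counterexamples with $R\to\infty$, allowing $f$ and $Q$ to vary, and pass to asymptotic cones at scale $R$. The limit of $f$ is a bi-Lipschitz embedding of a product of $\nu$ everywhere branching real trees. So it preserves medians. A sequence of regions $V$ defines a limit pseudometric $\hd_V$. Say that $V$ {\em carries} a pair of points if $\hd_V$ vanishes on their images. By (G1), each pair has a smallest carrier, which is nonempty if the points differ.

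Consider a rectangle with sides in two different factors, and let $x_{00},x_{10},x_{11},x_{01}$ represent the images of its corners. In the curve graph of a domain $U$, let $h_U$ be the distance between geodesics $[x_{00},x_{01}]$ and $[x_{10},x_{11}]$. Let $v_U$ be the distance between $[x_{00},x_{10}]$ and $[x_{01},x_{11}]$. Let $r_U$ be the sum, over the four corners, of the Gromov product of the two neighbors based at that corner. Tree approximation gives
\[ d_U(x_{0j},x_{1j})\le h_U+r_U+O(1),\qquad d_U(x_{j0},x_{j1})\le v_U+r_U+O(1). \]
In the cone, each corner is the median of itself and its two neighbors. So $\sum_U[r_U]=o(R)$.

We claim that if $h_U$ and $v_{U'}$ exceed a uniform constant, then $U$ and $U'$ are disjoint. They are unequal by hyperbolicity. If $U\subsetneq U'$, one of the two horizontal geodesics for $U'$ stays far from $\partial U$, and the bounded geodesic image theorem bounds $h_U$. The opposite inclusion is symmetric. If $U$ and $U'$ overlap, Behrstock's inequality says that each corner is near $\partial U'$ in $U$ or near $\partial U$ in $U'$. Corners of the first kind lie in one column, and those of the second kind lie in one row. This leaves a corner uncovered, which proves the claim.

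Taking spans, we obtain disjoint regions $V^h$ and $V^v$ which carry both horizontal sides and both vertical sides, respectively. If $V\subset V^h$ carries one horizontal side, then the other is carried by $(V\cup V^v)\wedge V^h=V$. So opposite sides have the same smallest carrier.

Let $V_i$ be the span of the smallest carriers of pairs in $i$-fibers. Finitely many pairs suffice, since complexity is bounded. Two pairs in different directions are parallel to sides of a rectangle, so the $V_i$ are disjoint. As $w(S')\le2\nu+1$, each $V_i$ is a domain of complexity at most two. The numbers $e_i(V_i,x,R)$ have ultralimit zero, a contradiction.

\step2 {\em There is a uniform $\epsilon_0>0$ such that, for each $\epsilon>0$ and each uniformly large $R$,}
\begin{equation}\label{scale}
e_i(V,x,R)\le\epsilon_0\quad\Longrightarrow\quad e_i(V,x,R/2)\le\epsilon.
\end{equation}

Again pass to a cone of counterexamples. Take $V_i$ from Step 1 and put $U=V\wedge V_i$. On the image of the fiber, $\hd_U$ and $\hd_V$ are comparable. We show that they vanish on the image of the ball of radius $1/2$. This is clear if $U=V_i$, and $U=\emptyset$ is impossible for small $\epsilon_0$.

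Otherwise $\xi(U)=1$ and $\xi(V_i)=2$. The fiber then embeds, with uniform bi-Lipschitz constant, in the cone of $\Pa(V_i)$, which is a real tree. In this tree $\hd_U$ is comparable to the distance obtained by collapsing the subtree $T$ that comes from $\Pa(U)$. The image of the unit ball has definite diameter before collapsing and diameter $O(\epsilon_0)$ afterward. So it lies within $O(\epsilon_0)$ of $T$.

Each point of the half ball is the midpoint of a segment of length one in the unit ball. Its image therefore lies on an arc whose endpoints are near $T$, at a definite distance from both endpoints. For small $\epsilon_0$ it lies in $T$, as required.

\step3 Fix $x$ and $i$, and a uniformly large $R_0$. Say that $V$ {\em fits at scale $k$} if $e_i(V,x,2^kR_0)\le\epsilon_0$. The empty region never fits. By (\ref{scale}) and (G1), if $V$ and $V'$ fit at scale $k+1$, then $V$, $V'$, and $V\wedge V'$ fit at scale $k$.

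The least total complexity of a fitting region is thus nondecreasing in $k$. Say that it is constant for $k\ge k_0$, and let $V_i$ realize it at scale $k_0+1$. If $V'$ fits at a scale $k>k_0$, then $V_i\wedge V'$ fits at scale $k_0$, so $V_i\subset V'$. Taking $V'$ of least complexity shows that $V_i$ fits at all scales.

By (\ref{scale}), $V_i$ is the smallest region with $e_i(V_i,x,R)\to0$, and the convergence is uniform. Any two slices of $Y_i$ are at finite distance, so $V_i$ depends only on $Y_i$. Call it $\phi(Y_i)$. By Step 1 the $V_i$ are disjoint. By (\ref{wt}) they are domains of complexity one, except that one of them may have complexity two.

\step4 By (G1), $\pi_{V_i}f$ is a uniform quasi-isometric embedding on each $i$-fiber. Two $i$-fibers give maps from the Farey graph to the hyperbolic space $\Pa(V_i)$ which are at finite distance, and hence agree at infinity. Each vertex of the Farey graph is a uniform center of an ideal triangle. So the two maps are uniformly close.

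If $\xi(V_i)=1$, then (G2) shows that $f(Q)$ is uniformly near $Q(V_i)$. If some $V_i$ has complexity two, then equality holds in (\ref{wt}), so each of its boundary curves also bounds another $V_j$. In either case $f(Q)$ is uniformly near $Q(\bigcup V_i)=\prod\Pa(V_i)$. Thus $f|_Q$ is uniformly close to a product map.

Finally let $Y$ be terminal. By cocompactness, each slice of $Y$ is uniformly close to a fiber of a full family containing $Y$. So it maps uniformly near a slice of $\phi(Y)$. The ideal triangle argument shows that the resulting map $f_Y$ is coarsely independent of the slice. The other coordinate defines $f_W$.

\paragraph{4.2. Dimension.} {\em Let $X$ be a surface whose components have complexity two or three, with total complexity $m$. Then $\Pa(X)$ does not embed quasi-isometrically in a product of fewer than $m$ Farey graphs.}

The curve complex of $X$ has dimension $m-1$ and nonzero rational homology in that degree \cite{Ha,IJ}. Choose a finite full subcomplex $L$ carrying a nonzero cycle. Let $G$ and $A$ be the right-angled Coxeter and Artin groups of $L$. Then $G$ has virtual cohomological dimension $m$ \cite[\S8.5]{Da}, and hence asymptotic dimension at least $m$ \cite{Dr}.

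It suffices to embed all finite subsets of $G$ in $\Pa(X)$ with uniform quasi-isometry constants. If the statement failed, an ultralimit would then embed $G$ in a product of $m-1$ trees, which is impossible.

For large $N$, the homomorphism $\rho$ defined on $A$ by $s\mapsto T_s^N$ is injective \cite{Ko}. Reading a reduced word for $u\in G$ as a positive word defines $\tilde u\in A$. Fix a marking $\mu$ with base $x_0$, and put $j(u)=\rho(\tilde u)x_0$. Twists have bounded orbits in $\Pa(X)$, so $j$ is Lipschitz, independently of $N$.

Write $\tilde u^{-1}\tilde v=s_1^{n_1}\cdots s_k^{n_k}$ with $k$ minimal. Then $k\ge d_G(u,v)$. Let $p_i$ be the prefix before $s_i^{n_i}$. Minimality implies that the elements $p_is_ip_i^{-1}$ are distinct, so the curves $\beta_i=\rho(p_i)s_i$ are distinct. A power of a twist changes the projection to any other annulus by a bounded amount. Therefore
\[ d_{\beta_i}(\mu,\rho(\tilde u^{-1}\tilde v)\mu)\ge N-O(k). \]
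A geodesic from $x_0$ to $\rho(\tilde u^{-1}\tilde v)x_0$ has length $O(k)$. If none of its vertices contained $\beta_i$, the left side would be $O(k)$. So for $N\gg k$, each $\beta_i$ appears along it, and $d(j(u),j(v))\ge k-m$. One value of $N$ serves for any given finite subset of $G$.

\paragraph{4.3. Weights.} {\em If $\xi(S)\ge1$, then $S'$ is connected and $\xi(S')=\xi(S)$. If $\xi(S)\ge4$, then $\phi$ takes terminal domains to terminal domains.}

The first statement is clear in complexity one. In complexity two it follows from 4.2. In complexity three, 4.1 gives two disjoint domains in $S'$, so $w(S')=4$, and $S'$ is connected by 4.2.

Let $\xi(S)\ge4$, and let $Y$ be terminal. Then
\[ w((\phi Y)^\perp)\le w(S')-w(\phi Y)\le w(S)-2=w(W). \]
By induction applied to $f_W$, equality holds throughout and $(\phi Y)^\perp$ is connected. If $S'$ were disconnected, $\phi Y$ would be its unique component of complexity one, for every $Y$. This is impossible for two disjoint choices of $Y$. So $S'$ is connected, and equality in (\ref{wt}) makes $\phi Y$ terminal.

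\paragraph{4.4. Other Domains.} Let $\xi(S)\ge4$. For any domain $A$, define $\phi(A)$ to be the smallest region $V$ such that $\hd_V$ is bounded on the image of a slice of $A$. It exists by (G1), and the definition extends the previous one and respects inclusion. Since $\Pa(A)$ embeds quasi-isometrically in $\Pa(\phi A)$, we have $w(\phi A)\ge w(A)$ by 4.3.

If a terminal domain $Y$ is disjoint from $A$, then $\phi Y$ is disjoint from $\phi A$, by 4.1. So if $Z'$ is spanned by images of terminal domains disjoint from $A$, then
\begin{equation}\label{span}
w(Z')\le w(S)-w(A).
\end{equation}
The inequality is strict if $Z'$ has a nonseparating boundary curve.

\section{Proof of $d(f,h)\le C$}

We now assume the hypotheses of the Main Theorem and argue by induction on $\xi(S)$.

\paragraph{5.1. Reduction.} {\em It suffices to find a homeomorphism $h$ that agrees with $\phi$ on all handles, or on all triples, provided that $S$ contains a domain of that kind.}

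By cocompactness, each $x$ is uniformly near $Q(Y_1)$ and $Q(Y_2)$ for two such domains whose boundaries fill $S$. Then $f(x)$ and $h(x)$ are both uniformly near $Q(hY_1)$ and $Q(hY_2)$. By (G2), all their projections are uniformly close. Now apply (G1).

\paragraph{5.2. The Induction, and Genus Zero.} Suppose that the complement $W$ of a terminal domain $Y$ satisfies the hypothesis of the Main Theorem. Then $f_W$ is close to a homeomorphism $h_Y:W\to(\phi Y)^\perp$, which agrees with $\phi$ on the domains in $W$.

If $W$ contains at least three punctures of $S$, then $h_Y$ takes them to punctures of $S'$. For each lies in a triple, and the image of this triple would not be terminal if the puncture went to $\partial\phi Y$.

Let $S=S_{0,n}$. If $n\le8$, we apply 3.1 and 3.2. If $n\ge9$, each close pair lies in some $W$ as above. So $\phi$ takes triples to triples and close pairs to close pairs, and $S'\cong S$. Again 3.2 applies.

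\paragraph{5.3. Genus One and Two.} {\em If $g\in\{1,2\}$, then $\phi$ agrees with a homeomorphism on triples.}

Here $p\ge5$, and 5.2 applies to every handle. In particular $S'$ is $S_{g,p}$ or $S_{g-1,p+3}$. An {\em arc} will join two distinct punctures. A {\em full disk} is a disk containing all the punctures. Any embedded forest of arcs lies in one.

\step1 Each full disk $\Delta$ misses a handle. So there is an embedding $h_\Delta:\Delta\to S'$ which agrees with $\phi$ on triples. An embedding of a disk with at least four punctures is determined up to isotopy by its effect on triples. Indeed, triples fill the disk, and close pairs determine all curves that surround two punctures.

Fix an arc or a puncture $e$ in $\Delta$. Its stabilizer is transitive on the full disks containing $e$. By the Birman exact sequence and the usual generators of surface braid groups, this stabilizer is generated by elements preserving $\Delta$ and by certain pushes of a single puncture. These pushes follow loops that miss a subdisk of $\Delta$ containing $e$ and the other $p-1$ punctures. Embeddings for consecutive disks agree on that subdisk.

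It follows that the $h_\Delta$ define a single map $\psi$ on arcs and punctures, and that they all have the same effect on orientation.

\step2 Choose a graph $\Gamma$ with the punctures as vertices, without loops or multiple edges, whose faces are disks. For example, add leaves to a cellular embedding of $K_5$. Any two edges lie in a full disk, and so does the star of any vertex. Hence $\psi(\Gamma)$ is an embedded graph with the same cyclic orders at its vertices, up to a global reversal.

Its neighborhood has genus $g$. So $S'\cong S$, the faces of $\psi(\Gamma)$ are disks, and $\psi|_\Gamma$ extends to a homeomorphism. After composing with the inverse, we may assume that $\psi$ fixes the vertices and edges of $\Gamma$ and that each $h_\Delta$ preserves orientation.

\step3 An embedded triangle of arcs with unpunctured interior lies in a full disk. So {\em if $\psi$ fixes two sides of such a triangle, it fixes the third.}

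Choose a puncture $z$. Given consecutive edges $za$ and $zb$, replace $zb$ by the third side of the triangle between them. Repeat until $z$ is a leaf, and then delete this leaf. We obtain a loopless graph $\Gamma_0$ of fixed arcs, with disk faces, and $z$ lies in a face. One arc from $z$ to a corner of this face is fixed. By the triangle rule, all of them are.

Now push a side of this face across $z$. The new edge forms a triangle with two fixed arcs at $z$, so it is fixed. Those arcs still join $z$ to corners of its face. Hence the new graph has the same properties.

Given any arc at $z$, we can push the edges that it crosses across $z$, one at a time, until it joins $z$ to a corner of its face. So all arcs at $z$ are fixed. Every other arc forms a triangle with two arcs at $z$. Thus each $h_\Delta$ is the inclusion, and $\phi$ fixes all triples.

\bigskip
From now on $g\ge3$. A {\em chain} is a sequence of curves in which consecutive terms cross once and all other pairs are disjoint. It is {\em nonseparating} if its complement is connected. Such chains of a given length form one orbit.

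Following Brendle--Margalit \cite{BM}, we call the handles $N(c_1\cup c_2)$ and $N(c_2\cup c_3)$ of a nonseparating chain a {\em sharing pair} for $c_2$. If $Y=N(c_1\cup c_2)$, then $Y$ and $T_{c_3}Y$ are a sharing pair for $c_1$, and every sharing pair has this form.

Putman's method, applied to $S$ cut along a nonseparating curve $a$, connects the handles containing $a$ through sharing pairs for $a$. Nonseparating curves are connected through pairs that cross once. So all handles are connected through sharing pairs.

\paragraph{5.4. Additive Functions.} Let $F$ be a function from handles to a rational vector space. Call $F$ {\em additive} if, for disjoint handles $Y_1,Y_2$ in an unpunctured genus two subsurface $X$ with one boundary curve, the sum $F(Y_1)+F(Y_2)$ depends only on $X$. This is analogous to Gleason's notion of a frame function.

\medskip\noindent{\em If $F$ is additive and $a_1,b_1,c$ is a nonseparating chain, then $t\mapsto F(T_c^tN(a_1\cup b_1))$ is affine. In particular, an additive function with finitely many values is constant.}

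\medskip
It suffices to treat one chain. Take a pair of pants with boundary curves $c,a_1,a_2$ and connected complement $R$. Then $R$ has positive genus. It contains a three-holed torus bounded by $c,a_1,a_2'$, where $a_2'$ cuts off $a_2$ and any remaining genus and punctures. In this torus we have the star relation \cite{Ge}
\[ (T_{\alpha_1}T_{\alpha_2}T_{\alpha_3}T_\beta)^3=T_cT_{a_1}T_{a_2'}. \]
Here the $\alpha_i$ separate the three holes from each other, and $\beta$ crosses each $\alpha_i$ once.

Choose disjoint arcs $t_1,t_2$ in $R$ from $c$ to $a_1,a_2$, so that $t_i$ meets only $\alpha_i$ among these four curves. Each twist in the relation other than $T_c$ fixes $t_1$ or $t_2$. So $T_c$ lies in the subgroup of $\mathrm{Mod}(R,\partial R)$ generated by the stabilizers of $t_1$ and $t_2$.

Close up the $t_i$ to disjoint curves $b_i$ through the pair of pants, and let $Y_i=N(a_i\cup b_i)$. A neighborhood of the pair of pants and the two arcs is a subsurface $X$ as above, and it contains $c$. So for $u\in\mathrm{Mod}(R,\partial R)$, additivity gives
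\[ \delta(u):=F(T_cuY_1)-F(uY_1)=F(uY_2)-F(T_cuY_2). \]
These two expressions show that $\delta$ is invariant under right multiplication by either stabilizer. Hence $\delta(T_c^t)$ is independent of $t$. The last assertion follows from connectivity through sharing pairs.

\paragraph{5.5. Handles.} {\em The map $\phi$ takes handles to handles.}

If $g\ge4$ or $p\ge3$, each handle lies in a domain $W$ as in 5.2. So suppose $g=3$ and $p\le2$. Then $S'=S_{3-k,p+3k}$ for some $k$, and any three disjoint terminal domains of $S'$ include exactly $3-k$ handles. The indicator function of ``$\phi Y$ is a handle'' is therefore additive, and hence constant. It remains to exclude the case that $S'$ is a sphere.

Let $X$ be as in 5.4, and let $X'$ be the span of the images of its handles. By (\ref{span}), $w(X')\le5$. If $X'$ is connected, it contains at most six punctures, and the images of any two disjoint handles of $X$ use all of them. If this held for every $X$, then the indicator function of ``$\phi Y$ contains $q$'' would be constant for each puncture $q$. This is absurd.

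So some $X'$ is the disjoint union of a triple $D$ and a domain of complexity at most two. Of any two disjoint handles in $X$, exactly one maps to $D$. Choose a handle $Y_2\subset X$ that does not. Put $B=X-Y_2\cong S_{1,2}$ and $A=S-X$. All handles of $B$ map to $D$. By cocompactness in $\Pa(B)$, the image of
\[ \Pi=\Pa(B)\times\Pa(A)\times\{y\},\qquad y\in\Pa(Y_2), \]
lies near $Q(D)$. Thus $D\subset\phi B\subset D\cup D^\perp$. As $w(\phi B)\ge3$, the region $\phi B$ is disconnected and has weight at least four.

For a handle $Y_3\subset A$, the regions $\phi B,\phi Y_2,\phi Y_3$ are disjoint, with total weight at least eight. Recall that $w(S')=7+p$. This excludes $p=0$. If $p=2$, then $A-Y_3$ is terminal in $S-Y_3$. Applying 4.4 to that surface gives a fourth disjoint region, and the total weight is at least ten. This excludes $p=2$.

If $p=1$, then $\phi Y_3$ is the complement of $\phi B\cup\phi Y_2$, so it does not depend on $Y_3$. By cocompactness in $\Pa(A)$, the set $f(\Pi)$ lies near $Q(D\cup\phi Y_2\cup\phi Y_3)$. This is a product of four Farey graphs, and the $\phi Y_2$ coordinate of $f(\Pi)$ is bounded. Since $A\cong B\cong S_{1,2}$, this contradicts 4.2.

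\paragraph{5.6. Sharing Pairs.} {\em The map $\phi$ takes sharing pairs to sharing pairs.}

We use the rational homology of $S'=S_{g',p'}$ with its punctures filled in. Let $H(Y)$ be the symplectic plane carried by $\phi Y$. Put $F(Y)=u\wedge v$, where $u,v$ is a symplectic basis of $H(Y)$.

\step1 Outside any $X$ as in 5.4 there are $g-2$ handles and $\lfloor p/3\rfloor$ triples, all disjoint. With two disjoint handles of $X$ they make $g+\lfloor p/3\rfloor=g'+\lfloor p'/3\rfloor$ terminal domains. Their images must include $g'$ handles, whose bivectors sum to the dual of the intersection form. So $F$ is additive.

For a sharing pair $Y,Y'$, it follows from 5.4 that $2F(Y')-F(Y)$ is again a value of $F$, and hence is decomposable. Squaring gives $F(Y)\wedge F(Y')=0$. So $H(Y)$ and $H(Y')$ {\em meet}, meaning that they have a nonzero common vector.

We will often use the following remark.
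\begin{itemize}
\item[$(*)$] A symplectic plane cannot meet two orthogonal symplectic planes, since it would then be isotropic.
\end{itemize}

Take a chain $c_0,\dots,c_6$. Put $Y_i=N(c_i\cup c_{i+1})$ and $H_i=H(Y_i)$. Consecutive handles are sharing pairs, and every sharing pair occurs as $Y_2,Y_3$. The handles $Y_i$ and $Y_j$ are disjoint when $|i-j|\ge3$. By $(*)$, $H_i$ is not orthogonal to $H_{i+2}$. Also $H_2\ne H_3$, since otherwise this plane would meet both $H_1$ and $H_4$. So the planes of a sharing pair meet in exactly a line.

\step2 The span $Z'$ of $\phi Y_2$ and $\phi Y_3$ is connected. The complement of $N(c_2\cup c_3\cup c_4)$ has weight $w(S)-4$, so $w(Z')\le4$ by (\ref{span}). Thus $Z'$ has genus one. It carries a three-dimensional space of homology classes, so it has nonseparating boundary curves, and (\ref{span}) is strict. Hence $Z'$ is an unpunctured torus with two nonseparating boundary curves.

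For $i=2,3$, the handle $\phi Y_i$ is the complement in $Z'$ of an arc $x_i$ joining the two boundary curves. The plane $H_0$ is orthogonal to $H_3$ but not to $H_2$. So it pairs nontrivially with a boundary curve of $Z'$. Since $\phi Y_0$ misses $\phi Y_3$, it contains a copy of $x_3$. Likewise $\phi Y_5$ contains a copy of $x_2$.

As $\phi Y_0$ and $\phi Y_5$ are disjoint, so are $x_2$ and $x_3$. They are not isotopic, so they cut $Z'$ into an annulus. This configuration is unique up to homeomorphism, and it is that of a sharing pair.

\paragraph{5.7. The Map on Curves.} {\em There is a map $\psi$ on nonseparating curves which takes the curve shared by any sharing pair to the curve shared by its image. For each handle $Y$, it restricts to an isomorphism $\Pa(Y)\to\Pa(\phi Y)$.}

\step1 Fix a handle $Y=N(c_1\cup c_2)$. The mapping class group of its complement is transitive on the handles $Y'=N(c_2\cup c_3)$ that form with $Y$ a sharing pair for $c_2$. Each generator fixes $Y'$ or is a twist $T_d$, where $c_1,c_2,c_3,d$ is a chain.

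Extend this to a chain $c_{-1},c_0,c_1,c_2,c_3,d$, and put $Y^*=N(c_{-1}\cup c_0)$. Then $Y^*$ misses $Y'$ and $T_dY'$, and $H(Y^*)$ is not orthogonal to $H(Y)$. Therefore
\[ H(Y)\cap H(Y')=H(Y)\cap H(Y^*)^\perp=H(Y)\cap H(T_dY'). \]
A curve in a handle is determined by its homology line. So the curve shared by $\phi Y$ and $\phi Y'$ is independent of $Y'$. By connectivity it depends only on $c_2$. This defines $\psi$, and $\psi(a)\subset\phi Y$ whenever $a\subset Y$.

\step2 Return to the chain of 5.6, and put $c_i'=\psi(c_i)$. If $c_2'=c_3'$, then $H_3$ meets $H_1$ and $H_4$, contrary to $(*)$. So $c_2'$ crosses $c_3'$, say $k$ times. Similarly $c_4'$ crosses $c_3'$. The curves $c_2'\subset\phi Y_1$ and $c_4'\subset\phi Y_4$ are disjoint.

Cut $Z'$ along $c_3'$. Then $c_2'$ becomes $k$ parallel arcs, which bound $k-1$ rectangles. The arcs of $c_4'$ lie in a different class, so they avoid these rectangles. On each side of $c_3'$, the one gap not occupied by a rectangle is therefore the gap that contains $c_4'\cap c_3'$. So the $k$ arcs close up to $k$ curves, and $k=1$. Thus $\psi$ preserves intersection number one.

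\step3 Put $a=c_2$ and $b_t=T_a^tc_3$. The two Farey triangles of $Y_2$ on the edge $\{a,b_0\}$ have third vertices $b_1$ and $b_{-1}$. Suppose that both map to a curve $b'$. The handle $T_a^tY_0$ misses $T_a^tY_3$, which contains $b_t$. So $b'$ is orthogonal to $H(T_a^{t}Y_0)$ for $t=\pm1$.

By 5.4, $F(T_a^tY_0)$ is affine in $t$. Contracting it with $b'$ shows that $b'$ is orthogonal to $H_0$. So is $\psi(b_0)$, and these two classes span $H_2$. But $H_0$ is not orthogonal to $H_2$.

Hence $\psi$ is injective on each pair of adjacent Farey triangles. It therefore induces a covering of the dual trivalent trees, and is an isomorphism.

\paragraph{5.8. $\psi$ Is Induced by a Homeomorphism.} We first show that $\phi$ is injective on handles. Let $Y,Y'$ be a sharing pair for $a$. Some $x\in Q(Y)$ containing $a$ is uniformly near $Q(Y')$. Then $f(x)$ is uniformly near $Q(\phi Y')$. The curve $\partial\phi Y'$ cuts $\phi Y$ and misses $\psi(a)$, so $f_Y(a)$ is uniformly close to $\psi(a)$. By 5.7, $f_Y$ is coarsely onto.

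If two handles had the same image, their slices would thus have images at finite Hausdorff distance. The slices themselves would then be at finite Hausdorff distance. Subsurface projections show that the handles are equal.

Next we show that $\psi$ is edge-preserving. Let $a$ and $b$ be distinct disjoint nonseparating curves. If $a\cup b$ does not separate, they lie in disjoint handles, and we are done. Suppose that it separates, and choose $c$ crossing each of them once. The handles $N(a\cup c)$ and $N(b\cup c)$ differ. So do their images $N(\psi a\cup\psi c)$ and $N(\psi b\cup\psi c)$. Thus $\psi a\ne\psi b$.

One side of $a\cup b$ has positive genus. It contains a chain $c_1,c_2,c_3$ whose neighborhood has $b$ as a boundary curve. Extend the chain by a curve $c_4$, and let $X$ be its neighborhood. The $\psi c_i$ form a chain whose neighborhood $X'$ has weight five. By (\ref{span}), $X'$ contains the images of all handles of $X$, and so it contains $\psi b$.

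The nonseparating curve $\psi b$ misses $\psi c_1,\psi c_2,\psi c_3$. It is therefore a boundary curve of their neighborhood. Since $\psi a$ also misses these three curves, it misses $\psi b$.

Finally we identify $S'$. In $S_{g,p}$, the largest number of distinct disjoint curves that each cross a given nonseparating curve once is $2g-2+p$. Euler characteristic gives the upper bound, and a cyclic arrangement of pairs of pants attains it. Applying $\psi$ gives $2g'+p'\ge2g+p$. Since $3g'+p'=3g+p$, we get $g'\le g$. By 5.5, $g'\ge g$. So $S'\cong S$.

By \cite{Ir2}, $\psi$ is induced by a homeomorphism $h$. Then $h$ agrees with $\phi$ on handles, and 5.1 completes the proof of the Main Theorem.

\section{One More Puncture}

We adapt to pants graphs the puncturing construction for curve complexes described by Rafi--Schleimer \cite{RS}.

\paragraph{Exotic Embeddings.} {\em Let $\xi(S)\ge3$, and let $S^+$ be $S$ with one more puncture. There is a quasi-isometric embedding $\Pa(S)\to\Pa(S^+)$ at infinite distance from every injective simplicial map.}

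Give $S$ a hyperbolic metric, with geodesic boundary in place of punctures. Choose geodesics $\gamma_1,\gamma_2$ that bound terminal domains and fill $S$. Make them cross so often that some complementary component is a disk. In this disk choose a point $q$ on no simple closed geodesic, and on no simple orthogeodesic of a geodesic pair of pants. Put $S^+=S-q$.

For a geodesic pants decomposition $x$, let $A$ be the pair of pants containing $q$. Define $s(x)$ by adding to $x$ a curve of $A-q$ that misses a simple orthogeodesic of $A$. These orthogeodesics cross each other at most twice, so $s(x)$ is well defined up to bounded distance.

Suppose that $x$ and $y$ differ by a move $\beta\to\beta'$ in a domain $B$ of complexity one. If $q\notin B$, the same curve can be added to both. If $q\in B$, then some simple orthogeodesic of $A$ has both ends on $\partial B$, and it crosses $\beta'$ at most twice. So, at bounded cost, we may take the curve added to $x$ to be a surgery of an arc of $\beta'\cap A$. Do the same for $y$. The resulting decompositions have bounded intersection number, and hence bounded distance.

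Thus $s$ is coarsely Lipschitz. Filling in $q$ is a Lipschitz left inverse, so $s$ is a quasi-isometric embedding.

By \cite{Ar}, all decompositions in the image of an injective simplicial map contain a fixed curve $\alpha$. Since $\gamma_1$ and $\gamma_2$ fill $S^+$, the curve $\alpha$ crosses some $\gamma_i$. Let $U$ be the side of $\gamma_i$ that does not contain $q$. The simplicial map has bounded projection to $U$, while $s$ has unbounded projection to $U$. So the two maps are at infinite distance.

\end{document}
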